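\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\td}{\operatorname{td}}

\begin{document}

\title{A dimension-free bound for the Elekes--Szab\'o problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the power saving in the Elekes--Szab\'o theorem can be chosen independently of the dimension. Let $V$ be an irreducible subvariety of a product of $s$ complex varieties of dimension $d$, such that any $s-1$ coordinates of $V$ are independent and generically determine the last up to finitely many choices. Unless $V$ comes from a commutative algebraic group, it contains
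\[ O(n^{s-1-\eta+\eps}) \]
points of any product of $n$-element sets in general position, where $\eta=1/6$ for $s=3$ and $\eta=1/3$ for $s\ge4$. The previous savings were of order $1/d$. For surfaces in $\CC^3$ we obtain $O(n^{12/7+\eps})$, which extends a bound of Solymosi and Zahl for the real numbers.
\end{abstract}

\section{Introduction}

We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ when $X\le CY$ for a constant $C$. The constant may depend on the varieties under discussion and on $\eps$, but never on the finite sets. Varieties are complex, and the degree of a reducible variety is the sum of the degrees of its components. Logarithms are binary, and $n\ge2$ throughout.

Let $s\ge3$, and let $W_1,\dots,W_s$ be irreducible affine varieties of dimension $d\ge1$. Call an irreducible subvariety $V\subset W_1\times\dots\times W_s$ {\em admissible} if it has dimension $(s-1)d$ and projects dominantly to the product of any $s-1$ of the factors.

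We say that $V$ {\em comes from} a connected algebraic group $G$ of dimension $d$ if there are irreducible $d$-dimensional varieties $\alpha_i\subset W_i\times G$, dominating both factors, with the following property. For every $x$ in some dense open subset of $V$, there are $g_1,\dots,g_s\in G$ such that
\[ (x_i,g_i)\in\alpha_i \ \text{ for all } i, \qquad g_1g_2\cdots g_s=1 . \]
A finite set $A_i\subset W_i$ is {\em $(\Delta,\tau)$-general} if no proper subvariety of $W_i$ of degree at most $\Delta$ contains more than $\tau$ of its points. For $d=1$, every finite set is $(\Delta,\Delta)$-general.

If the sets $A_i$ have at most $n$ points, and are $(\Delta,O(1))$-general with $\Delta$ large enough, then $V$ contains $O(n^{s-1})$ points of their product. Elekes and Szab\'o~\cite{es12} discovered, for $s=3$, that this improves to
\begin{equation}\label{eq:saving}
|V\cap(A_1\times\dots\times A_s)|\ll n^{s-1-\eta}
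\end{equation}
for some $\eta>0$, unless $V$ comes from a group. Bays and Breuillard~\cite{bb21} extended the theorem to every $s$, and showed that the only exceptions come from commutative groups. Chernikov, Peterzil and Starchenko~\cite{cps24} obtained explicit values of $\eta$, of order $1/d$. These proofs rely on incidence bounds that approach the K\H{o}v\'ari--S\'os--Tur\'an bound as the dimension grows, and so they leave the following question open.

\begin{question}\label{q:main}
Does \eqref{eq:saving} hold with an absolute constant $\eta>0$, for every admissible $V$ that does not come from a commutative group?
\end{question}

More is known when $d=1$. Raz, Sharir and de Zeeuw proved \eqref{eq:saving} over $\CC$ with $\eta=1/6$ for $s=3$~\cite{rsz16}, and with $\eta=1/3$ for $s=4$~\cite{rsz18}. For $s=3$ and sets of real numbers, Solymosi and Zahl~\cite{sz24} reached $\eta=2/7$ by counting only those solutions that are close to each other in the order of $\RR$. A construction of Makhul, Roche-Newton, Warren and de Zeeuw~\cite{mrwz20} shows that $\eta$ cannot exceed $1/2$ for $s=3$.

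We answer Question~\ref{q:main} affirmatively. Up to $\eps$, the exponents of Raz, Sharir and de Zeeuw hold in every dimension.

\begin{theorem}\label{th:main}
Let $V$ be admissible, and suppose that it does not come from a commutative group. There is $\Delta=\Delta(V)$ such that, for any $\eps>0$, any $1\le\tau\le n^{1/2}$, and any $(\Delta,\tau)$-general sets $A_i\subset W_i$ of size at most $n$,
\[ |V\cap(A_1\times\dots\times A_s)|\ll n^{s-1+\eps}\left(\frac{\tau^2}{n}\right)^{\eta}, \]
where
\[ \eta=\begin{cases}
1/3 & \text{if } s\ge4,\\
1/5 & \text{if $s=3$ and $V$ does not come from a group},\\
1/6 & \text{if $s=3$ and $V$ comes from a noncommutative group}.
\end{cases} \]
\end{theorem}

In particular, there is a power saving even if proper subvarieties are allowed to contain $n^{0.49}$ points of each set. Connected groups of dimension one are commutative, so Theorem~\ref{th:main} already lowers the exponent $11/6$ of~\cite{rsz16} to $9/5+\eps$. In that case the method gives more.

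\begin{theorem}\label{th:complex}
Let $F\in\CC[x,y,z]$ be irreducible and depend on all three variables, and suppose that its zero set $V$ does not come from a group. Then, for any $\eps>0$ and any $A,B,C\subset\CC$ of size at most $n$,
\[ |V\cap(A\times B\times C)|\ll n^{12/7+\eps}. \]
\end{theorem}

We do not claim that these exponents are optimal, and we do not know whether $12/7$ holds for $d>1$.

\paragraph{Overview}
The starting point is an idea from the work of Basit and Lund~\cite{bl19} on sums and products of quaternions. They carry an order-based argument from $\RR$ to $\RR^4$ by joining each point to its $M$ nearest neighbors, and showing that the resulting neighborhoods overlap about as little as intervals do. Earlier uses of nearest neighbors for this purpose include~\cite{solymosi05,kr13}. We do the same for the order-based argument of Solymosi and Zahl.

Euclidean neighbors are not suitable here, because algebraic correspondences can distort distances arbitrarily. In Section~\ref{sec:neighbors} we instead construct neighbor graphs that are respected, on average, by all correspondences of bounded complexity at once. The construction combines the constant-degree polynomial partitioning of Solymosi and Tao~\cite{st12} with the idea of partitioning the two factors of a Cartesian product separately, as in Solymosi and de Zeeuw~\cite{sdz18}. The exponents it yields do not depend on the dimension.

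In Section~\ref{sec:proof} we count pairs of neighboring solutions in two ways. This gives a power saving unless the fibers of $V$ coincide too often. As in~\cite{es12,bb21,cps24}, such coincidences produce a group.

\section{Preliminaries}\label{sec:prelims}

We use the standard uniformity properties of constructible families. Projections, fiberwise closures, and conditions on the dimension of a fiber are constructible. The closures of the members of a family have bounded degree, and the finite members have bounded size.

A constructible set is {\em bounded} if it belongs to a constructible family that depends only on the varieties under discussion. Only finitely many families will occur. We take $\Delta$ so large that each of their members of dimension less than $d$ in $W_i$ lies in a proper subvariety of degree at most $\Delta$. From now on, the sets $A_i\subset W_i$ are $(\Delta,\tau)$-general and have size at most $n$, where $1\le\tau\le n$.

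\begin{lemma}\label{le:sz}
Let $0\le j\le r$, and let $Y\subset W_1\times\dots\times W_r$ be bounded, with $\dim Y<(j+1)d$. Then
\[ |Y\cap(A_1\times\dots\times A_r)|\ll\tau^{r-j}n^j. \]
\end{lemma}
\begin{proof}
The case $j=r$ is trivial. For $j<r$ we use induction on $r$, and consider the fibers of $Y$ over $W_1$. Those of dimension at least $jd$ lie over a set of dimension less than $d$. Hence at most $\tau$ of them lie over $A_1$, and each contributes $O(\tau^{r-1-j}n^j)$. The remaining fibers are empty if $j=0$. If $j\ge1$, at most $n$ of them lie over $A_1$, and each contributes $O(\tau^{r-j}n^{j-1})$.
\end{proof}

\subsection{Results from incidence geometry}

A {\em cell} of a real polynomial $f$ on $\RR^D$ is a connected component of $\{f\ne0\}$. A semialgebraic set has {\em complexity} at most $\kappa$ if it is a Boolean combination of sign conditions on at most $\kappa$ polynomials of degree at most $\kappa$.

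\begin{theorem}[Guth and Katz~\cite{gk15}]\label{th:gk}
For any finite $P\subset\RR^k$ and $R\ge1$, there is a nonzero polynomial of degree $O_k(R^{1/k})$ with at most $|P|/R$ points of $P$ in each cell.
\end{theorem}

The following consequence is well known; see~\cite{mp15}.

\begin{corollary}\label{co:gk}
Let $H\subset\CC^D$ be an irreducible variety of dimension $k\ge1$, let $P\subset H\cap\RR^D$ be finite, and let $R\ge1$. There is a real polynomial of degree $O_D(R^{1/k})$, not identically zero on $H$, with at most $|P|/R$ points of $P$ in each cell.
\end{corollary}
\begin{proof}
A generic linear map $\pi:\CC^D\to\CC^k$ with real coefficients is dominant on $H$ and injective on $P$. Apply Theorem~\ref{th:gk} to $\pi(P)$, and compose the resulting polynomial with $\pi$.
\end{proof}

A semialgebraic set of bounded complexity lies in a real algebraic set of the same dimension and of bounded complexity. Hence the bound of Barone and Basu~\cite{bb12} on the number of connected components of sign conditions gives the next statement.

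\begin{theorem}\label{th:cells}
A semialgebraic subset of $\RR^D$ of dimension at most $k$ and complexity at most $\kappa$ meets $O_{D,\kappa}(t^k)$ cells of any polynomial of degree at most $t$, where $t\ge1$.
\end{theorem}

The last result is needed only for Theorem~\ref{th:complex}.

\begin{theorem}[Sheffer, Szab\'o and Zahl~\cite{ssz18}]\label{th:ssz}
Consider at most $N$ points in $\CC^2$, and at most $N$ algebraic curves of degree at most $\kappa$. Suppose that any two of the points lie on at most $\kappa$ of the curves, and any two of the curves share at most $\kappa$ of the points. Then there are $O_{\kappa,\eps}(N^{4/3+\eps})$ incidences.
\end{theorem}

\subsection{Results on group configurations}

Let $K\subset\CC$ be a countable algebraically closed field over which our varieties are defined. For a tuple $x$ of complex numbers, $\td(x)$ is the transcendence degree of $K(x)$ over $K$. Tuples are {\em independent} if their transcendence degrees add. Two tuples are {\em interalgebraic} if each is algebraic over the field generated by $K$ and the other.

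Part (i) below is Hrushovski's group configuration theorem; see~\cite[Chapter 5]{pillay96} and~\cite[Section 3]{bb21}. Part (ii) is the theorem on abelian $s$-gons from~\cite[Section 4]{cps24}, specialized to $\CC$.

\begin{theorem}\label{th:config}
Suppose that each tuple in the hypotheses below has transcendence degree $d$. The conclusions hold after replacing $K$ by a larger countable algebraically closed subfield of $\CC$, independent from the tuples.
\begin{enumerate}
\item[(i)] Given $a,a',b,b',c,e$, call the triples
\[ \{a,b,c\},\quad\{a',b',c\},\quad\{a,a',e\},\quad\{b,b',e\} \]
{\em lines}. Suppose that each line, and each pair within a line, has transcendence degree $2d$, and that every other triple is independent. Then there are a connected algebraic group $G$ over $K$ and independent generic $g,h\in G$ such that $a,b,c$ are interalgebraic with $g,h,gh$, respectively.

\item[(ii)] Let $s\ge4$. Suppose that any $s-1$ of $x_1,\dots,x_s$ are independent, and that the remaining one is algebraic over them. Suppose also that for all $i\ne j$ there is a tuple $e_{ij}$ that is algebraic both over $(x_i,x_j)$ and over $(x_l)_{l\ne i,j}$. Then there are a connected commutative algebraic group $G$ over $K$ and generic $g_1,\dots,g_s\in G$, with product $1$, such that each $x_i$ is interalgebraic with $g_i$.
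\end{enumerate}
\end{theorem}

If $(a,b,c)$, respectively $(x_1,\dots,x_s)$, is a generic point of $V$, then $V$ comes from $G$. To see this, put $(x_1,x_2,x_3)=(a,b,c)$ and $(g_1,g_2,g_3)=(g,h,(gh)^{-1})$ in case (i), and let $\alpha_i$ be the locus of $(x_i,g_i)$ over $K$. The required property of a point of $V$ is constructible over $K$ and holds at a generic point, so it holds on a dense open set.

\section{Neighbor graphs}\label{sec:neighbors}

In this section, implied constants depend on fixed parameters $D$, $\kappa$ and $\eps$. Call $X\subset\RR^D\times\RR^D$ {\em thin} if it is semialgebraic of complexity at most $\kappa$, and every fiber of either projection $X\to\RR^D$ has at most $\kappa$ points.

A {\em packing} is a finite family of pairwise disjoint finite subsets of $\RR^D$. For packings $\cA$ and $\cB$, let
\[ \crs(\cA,\cB):=\max_{X\text{ thin}}\,|\{(P,P')\in\cA\times\cB: X\cap(P\times P')\ne\emptyset\}|. \]
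The {\em support} of $(\cA,\cB)$ is $(\bigcup\cA)\times(\bigcup\cB)$.

When $D=1$, we can cut two sets of size $n$ into blocks of $M$ consecutive points, and then $\crs(\cA,\cB)\ll n/M$. The next lemma achieves almost the same bound for every $D$.

\begin{lemma}\label{le:packing}
Let $A,B\subset\RR^D$ have size at most $n$, and let $1\le M\le n$. Then $A\times B$ is the union of the supports of $O((\log n)^{2D})$ pairs of packings $(\cA,\cB)$, such that all members of $\cA$ and $\cB$ have size at most $M$, and
\[ \crs(\cA,\cB)\ll(n/M)^{1+\eps}. \]
\end{lemma}
\begin{proof}
Say that a pair $(\cA,\cB)$ has {\em type} $(k,\ell,\delta,m)$ if the following hold:
\begin{itemize}
\item all members of $\cA$ and $\cB$ have size at most $m$;
\item each member of $\cA$ lies in an irreducible subvariety of $\CC^D$ of dimension $k$ and degree at most $\delta$;
\item each member of $\cB$ lies in an irreducible subvariety of $\CC^D$ of dimension $\ell$ and degree at most $\delta$.
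\end{itemize}
We prove a more general claim by induction on $k+\ell$.

\smallskip
{\em If $(\cA,\cB)$ has type $(k,\ell,\delta,m)$ and $m\ge M$, then its support is the union of the supports of $O_\delta((1+\log(m/M))^{k+\ell})$ pairs $(\cA',\cB')$, whose members have size at most $M$, and which satisfy}
\begin{equation}\label{eq:claim}
\crs(\cA',\cB')\ll_\delta(m/M)^{1+\eps}\crs(\cA,\cB).
\end{equation}
The lemma is the case $\cA=\{A\}$, $\cB=\{B\}$, which has type $(D,D,1,n)$.

If $k=0$, the members of $\cA$ are single points. Splitting the members of $\cB$ into single points multiplies $\crs$ by at most $\kappa$, which proves the claim. The case $\ell=0$ is symmetric.

Suppose that $k,\ell\ge1$, and let $R\ge2$ be a constant to be chosen shortly. Starting from $(\cA_0,\cB_0)=(\cA,\cB)$, we construct pairs $(\cA_j,\cB_j)$ of type $(k,\ell,\delta,m/R^j)$. For each $P\in\cA_j$, let $H_P$ be its variety, and let $f_P$ be the polynomial from Corollary~\ref{co:gk}. The nonempty intersections of $P$ with the cells of $f_P$ become members of $\cA_{j+1}$.

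The other points of $P$ lie on $H_P\cap\{f_P=0\}$. Every component of this variety has dimension $k-1$. By B\'ezout's theorem, the number and the degrees of the components are at most some $\delta'=\delta'(D,\delta,R)\ge\delta$. Assign each of these points to one component that contains it. The resulting subsets, for all $P\in\cA_j$, form a packing $\cA_j^0$. Define $\cB_{j+1}$ and $\cB_j^0$ in the same way.

Now fix a thin set $X$ and members $P\in\cA_j$, $P'\in\cB_j$. Both projections of $X$ have finite fibers, so the semialgebraic set $X\cap(H_P\times H_{P'})$ has dimension at most $\min(k,\ell)$. Its complexity is $O_\delta(1)$. The polynomial $f_P(x)f_{P'}(y)$ has degree $O(R^{1/\min(k,\ell)})$, and its cells are the products of a cell of $f_P$ and a cell of $f_{P'}$. By Theorem~\ref{th:cells}, the set $X\cap(P\times P')$ meets at most $C_1R$ of these products, where $C_1$ depends only on $D,\kappa,\delta$. Choose $R$ so that $R^\eps\ge C_1$. Then
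\begin{equation}\label{eq:level}
\crs(\cA_j,\cB_j)\le R^{(1+\eps)j}\crs(\cA,\cB).
\end{equation}

Stop at the least $J\ge0$ with $m/R^J\le M$. Thus $R^J\le Rm/M$ and $J\le1+\log(m/M)$. The support of $(\cA,\cB)$ is the union of the supports of
\[ (\cA_J,\cB_J),\qquad(\cA_j^0,\cB_j),\qquad(\cA_j,\cB_j^0)\qquad(0\le j<J). \]
The first pair satisfies \eqref{eq:claim}, by \eqref{eq:level}. The pair $(\cA_j^0,\cB_j)$ has type $(k-1,\ell,\delta',m/R^j)$, and $\crs(\cA_j^0,\cB_j)\le\delta'\crs(\cA_j,\cB_j)$. By induction and \eqref{eq:level}, it can be replaced by $O_\delta((1+\log(m/M))^{k+\ell-1})$ pairs, with members of size at most $M$, and with
\[ \crs(\cA',\cB')\ll_\delta\left(\frac{m}{R^jM}\right)^{1+\eps}R^{(1+\eps)j}\crs(\cA,\cB). \]
This is \eqref{eq:claim}. The pairs $(\cA_j,\cB_j^0)$ are treated symmetrically, and summing over $j$ gives the stated number of pairs.
\end{proof}

We regard two points as neighbors when they belong to the same member of a packing. This gives the form of the lemma that we will use.

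\begin{corollary}\label{co:neighbors}
Let $A,B,M$ be as in Lemma~\ref{le:packing}. Let $(X_y)$ be a family of thin sets with at most $t$ indices $y$, and let $E$ be a set of triples $(a,b,y)$ with $(a,b)\in X_y\cap(A\times B)$. There are sets $N_A\subset A^2$ and $N_B\subset B^2$, each of size at most $nM$, such that the number of pairs
\[ (a,b,y),\ (a',b',y)\in E\quad\text{with}\quad(a,a')\in N_A,\ (b,b')\in N_B \]
is
\[ \gg\frac{|E|^2M}{t\,n^{1+\eps}}. \]
\end{corollary}
\begin{proof}
Apply Lemma~\ref{le:packing} with $\eps/2$. For one of the pairs $(\cA,\cB)$, there are $\gg|E|/(\log n)^{2D}$ triples in $E$ whose first two entries lie in its support. Classify these triples by $y$ and by the members of $\cA$ and $\cB$ containing $a$ and $b$. There are $O(tn^{1+\eps/2}/M)$ classes. By the Cauchy--Schwarz inequality, the number of ordered pairs of triples in the same class is at least as large as claimed. Take $N_A=\bigcup_{P\in\cA}P^2$ and $N_B=\bigcup_{P'\in\cB}(P')^2$.
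\end{proof}

\section{Main Theorem}\label{sec:proof}

Section~\ref{sec:setup} introduces a measure of how often the fibers of a relation coincide. Sections~\ref{sec:four}--\ref{sec:group} treat the three cases of Theorem~\ref{th:main}, and Section~\ref{sec:complex} proves Theorem~\ref{th:complex}. By taking real and imaginary parts, we view all the $W_i$ as subsets of one space $\RR^D$.

\subsection{Initial setup}\label{sec:setup}

Call a constructible set $Q\subset W_1\times\dots\times W_s$ {\em fiber-finite} if any $s-1$ coordinates of a point of $Q$ determine the last up to finitely many choices. The number of choices is then $O(1)$.

An admissible $V$ has a dense open fiber-finite subset $V^\circ$, since its projections are generically finite. We choose $K$ so that $V^\circ$ is defined over it. By Lemma~\ref{le:sz}, the set $V\setminus V^\circ$ contains $O(\tau^2n^{s-2})$ points of $A_1\times\dots\times A_s$. For $\tau\le n^{1/2}$, this is within all the bounds we wish to prove. Hence it suffices to count points of $V^\circ$, and we may shrink $V^\circ$ further when convenient.

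For the rest of this subsection, let $s\ge4$ and let $Q$ be fiber-finite and defined over $K$. For $p=(x_1,x_2)\in W_1\times W_2$, put
\[ \Gamma_p:=\{y\in W_3\times\dots\times W_s:(p,y)\in Q\}. \]
This set has dimension at most $(s-3)d$. Say that $p$ and $p'$ are {\em related} if
\[ \dim(\Gamma_p\cap\Gamma_{p'})=(s-3)d, \]
and let $\Sigma$ be the constructible set of related pairs $(p,p')$. We call $Q$ {\em degenerate} if $\dim\Sigma\ge3d$.

\begin{lemma}\label{le:related}
\begin{enumerate}
\item[(i)] Given $p$ and $x_1'$, there are $O(1)$ points $(x_1',x_2')$ related to $p$.
\item[(ii)] If $p$ and $p'$ are not related, then $\Gamma_p\cap\Gamma_{p'}$ contains $O(\tau n^{s-4})$ points of $A_3\times\dots\times A_s$.
\item[(iii)] If $Q$ is not degenerate, there is a proper subvariety $Y\subset W_1\times W_2$, depending only on $Q$, such that every $p\notin Y$ is related to $O(\tau)$ points of $A_1\times A_2$.
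\end{enumerate}
\end{lemma}
\begin{proof}
(i) The closure of $\Gamma_p$ has $O(1)$ components of dimension $(s-3)d$. If $p'$ is related to $p$, then $\Gamma_{p'}$ contains a dense open subset of one of them. Any finitely many sets $\Gamma_{p'}$ that do so for the same component have a common point $y$. Since $(x_1',y)$ determines $x_2'$ up to $O(1)$ choices, the claim follows.

(ii) The projection of $\Gamma_p\cap\Gamma_{p'}$ to $W_3\times\dots\times W_{s-1}$ has fibers of size $O(1)$, and its image has dimension less than $(s-3)d$. Apply Lemma~\ref{le:sz} to the image.

(iii) Project $\Sigma$ to the coordinates $(p,x_1')$. The image has dimension less than $3d$. Let $Y$ be the closure of the set of those $p$ over which the image has a fiber of dimension $d$. Then $\dim Y<2d$. For $p\notin Y$, at most $\tau$ values $x_1'\in A_1$ occur, and (i) finishes the proof.
\end{proof}

\begin{lemma}\label{le:degenerate}
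If $Q$ is degenerate, there are a point $(p,y)\in Q$ with $\td(p,y)=(s-1)d$, and a tuple $e$ with $\td(e)=d$, such that $e$ is algebraic both over $K(p)$ and over $K(y)$.
\end{lemma}
\begin{proof}
Choose $(p,p')\in\Sigma$ with $\td(p,p')\ge3d$. By Lemma~\ref{le:related}(i), $x_2'$ is algebraic over $K(p,x_1')$. Hence $\td(p,p')=3d$ and $\td(p)=2d$.

Choose $y\in\Gamma_p\cap\Gamma_{p'}$ of transcendence degree $(s-3)d$ over $K(p,p')$. Then $\td(p,y)=(s-1)d$. As $Q$ is fiber-finite, any $s-1$ coordinates of $(p,y)$ are independent and generic. In particular, $\td(y)=(s-2)d$.

Let $Z$ be the locus of $y$ over the algebraic closure of $K(p,p')$, and let $e$ generate the field of definition of $Z$. The variety $Z$ is a component of the closure of $\Gamma_p$, and also of the closure of $\Gamma_{p'}$. Therefore $e$ is algebraic over both $K(p)$ and $K(p')$, and submodularity of transcendence degree gives
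\[ \td(e)\le\td(p)+\td(p')-\td(p,p')\le d. \]
On the other hand,
\[ (s-2)d=\td(y)\le\td(y,e)=\td(e)+(s-3)d. \]
So equality holds throughout. That is, $\td(e)=d$ and $e$ is algebraic over $K(y)$.
\end{proof}

\subsection{The case when $s\ge4$}\label{sec:four}

\begin{proposition}\label{pr:count}
If $s\ge4$, and $Q$ is fiber-finite and not degenerate, then
\[ |Q\cap(A_1\times\dots\times A_s)|\ll\tau^{2/3}n^{s-4/3+\eps}. \]
\end{proposition}
\begin{proof}
Let $Y$ be as in Lemma~\ref{le:related}(iii). By Lemma~\ref{le:sz}, it contains $O(\tau n)$ points $p$ of $A_1\times A_2$. These account for $O(\tau n^{s-2})$ solutions, which is acceptable since $\tau\le n$. Let $E$ be the set of the remaining solutions $(p,y)$. We may assume that $E$ is nonempty.

The sets $X_y=\{p:(p,y)\in Q\}$ are thin, with $\kappa=O(1)$, and at most $n^{s-2}$ values of $y$ occur. Put
\[ M=C_0\,\tau n^{s-1+\eps}/|E|, \]
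where $C_0$ is a large constant. Then $M\ge1$, because $|E|\ll n^{s-1}$. If $M>n$, then $|E|\ll\tau n^{s-2+\eps}$ and we are done. Otherwise, Corollary~\ref{co:neighbors} provides $\gg C_0\tau|E|$ pairs $(p,y),(p',y)\in E$, with an implied constant independent of $C_0$. Among them there are at most $(nM)^2$ different values of $(p,p')$.

By Lemma~\ref{le:related}(iii), only $O(\tau|E|)$ of these pairs have $p$ related to $p'$. For large $C_0$, this is at most half of them. By Lemma~\ref{le:related}(ii), each unrelated $(p,p')$ occurs with $O(\tau n^{s-4})$ values of $y$. Hence
\[ \tau|E|\ll\tau n^{s-4}(nM)^2. \]
Substituting the value of $M$ gives $|E|^3\ll\tau^2n^{3s-4+2\eps}$.
\end{proof}

Now let $V$ be admissible, with $s\ge4$. If $V^\circ$ is not degenerate for some ordering of the coordinates, Proposition~\ref{pr:count} gives the bound in Theorem~\ref{th:main} with $\eta=1/3$.

Otherwise, for each $i\ne j$, Lemma~\ref{le:degenerate} gives a generic point $x$ of $V$ and a tuple $e_{ij}$ as in Theorem~\ref{th:config}(ii). All generic points of $V$ are conjugate under automorphisms of $\CC$ over $K$, so one point $x$ serves for all $i,j$. It follows that $V$ comes from a commutative group, contrary to our assumption.

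\subsection{The case when $s=3$ and there is no group}\label{sec:three}

Write $A,B,C$ for $A_1,A_2,A_3$, and define $Q\subset W_1^2\times W_2^2$ by
\[ Q:=\{(a,a',b,b'):(a,b,c),(a',b',c)\in V^\circ\text{ for some }c\}. \]
Any three coordinates determine $c$, and then the fourth coordinate, up to $O(1)$ choices. So $Q$ is fiber-finite.

\begin{lemma}\label{le:group}
If $Q$ is degenerate, then $V$ comes from a group.
\end{lemma}
\begin{proof}
Let $(a,a',b,b')$ and $e$ be given by Lemma~\ref{le:degenerate}, and let $c$ be as in the definition of $Q$. Any three of $a,a',b,b'$ are independent and generic, and the six tuples together have transcendence degree $3d$. We check the hypotheses of Theorem~\ref{th:config}(i).

The triples $(a,b,c)$ and $(a',b',c)$ are generic points of $V$, so these two lines have the required property. Since $e$ is algebraic over $K(a,a')$, we have $\td(a,a',e)=\td(a,a')=2d$. Since $e$ is algebraic over $K(b,b')$, it is independent from $a$, and also from $a'$. Thus $\td(a,e)=\td(a',e)=2d$. The line $\{b,b',e\}$ is symmetric.

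Finally, a triple that is not a line consists of two members of some line $L$ and one tuple outside $L$. The two lines through the latter tuple both meet $L$, and they contain the other two tuples outside $L$. So all six tuples are algebraic over the triple, which is therefore independent. Theorem~\ref{th:config}(i) now applies.
\end{proof}

Suppose that $V$ does not come from a group. Then $Q$ is not degenerate, and Lemma~\ref{le:related}(iii) gives a proper subvariety $Y\subset W_1^2$. The points $a$ with $\{a\}\times W_1\subset Y$ form a proper subvariety of $W_1$, and so they account for $O(\tau n)$ solutions. Let $E\subset V^\circ\cap(A\times B\times C)$ consist of the other solutions, and assume that it is nonempty. For each $(a,b,c)\in E$, at most $\tau$ elements $a'\in A$ satisfy $(a,a')\in Y$.

Put
\begin{equation}\label{eq:M}
M=C_0\,\tau n^{2+\eps}/|E|,
\end{equation}
with $C_0$ a large constant. As before, $M\ge1$, and we are done if $M>n$. Apply Corollary~\ref{co:neighbors} to the thin sets $X_c=\{(a,b):(a,b,c)\in V^\circ\}$, for $c\in C$. We obtain $N_A$, $N_B$, and $\gg C_0\tau|E|$ pairs $(a,b,c),(a',b',c)\in E$.

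Only $O(\tau|E|)$ of these pairs have $(a,a')\in Y$, because $(a',c)$ determines $b'$ up to $O(1)$ choices. Also, $(a,b)$ determines $c$ up to $O(1)$ choices. Therefore, for large $C_0$,
\begin{equation}\label{eq:lower}
\tau|E|\ll I,\qquad\text{where}\quad I:=|Q\cap((N_A\setminus Y)\times N_B)|.
\end{equation}

To bound $I$ from above, we use the Cauchy--Schwarz inequality:
\[ I^2\le|N_B|\sum_{p,p'\in N_A\setminus Y}|\Gamma_p\cap\Gamma_{p'}\cap N_B|. \]
By Lemma~\ref{le:related}(iii), the related pairs contribute $O(\tau I)$ to the sum. By Lemma~\ref{le:related}(ii), each of the other pairs contributes $O(\tau)$. Hence $I^2\ll nM(\tau I+\tau(nM)^2)$. Since $\tau\le nM$, this gives
\[ I\ll\tau^{1/2}(nM)^{3/2}. \]
Together with \eqref{eq:M} and \eqref{eq:lower}, we get $|E|^{5/2}\ll\tau n^{9/2+3\eps/2}$. Thus
\[ |E|\ll\tau^{2/5}n^{9/5+\eps}, \]
which is Theorem~\ref{th:main} with $\eta=1/5$.

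\subsection{The case when $s=3$ and the group is noncommutative}\label{sec:group}

Here we use centralizers to show that a suitable relation is not degenerate. Neighboring elements and centralizers were also used together by Breuillard and Green~\cite{bg12}, in unitary groups.

Suppose that $V$ comes from a noncommutative connected group $G$. After composing $\alpha_3$ with inversion, the defining equation becomes $g_1g_2=g_3$. Fix a dense affine open set $U\subset G$. Choose dense open sets $\alpha_i^\circ\subset\alpha_i$, contained in $W_i\times U$, on which both projections have finite fibers. The image of $\alpha_i\setminus\alpha_i^\circ$ in $W_i$ has dimension less than $d$. So, after shrinking $V^\circ$, every $x\in V^\circ$ has a solution of $g_1g_2=g_3$ with $(x_i,g_i)\in\alpha_i^\circ$.

Let $S_i\subset U$ be the set of points that correspond to points of $A_i$ under $\alpha_i^\circ$. Then $|S_i|\ll n$, and
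\[ |V^\circ\cap(A_1\times A_2\times A_3)|\ll T:=|\{(u,v,w)\in S_1\times S_2\times S_3:uv=w\}|. \]
A bounded subset of $U$ of dimension less than $d$ corresponds to a bounded subset of $W_i$ of dimension less than $d$. Hence it contains $O(\tau)$ points of $S_i$, and Proposition~\ref{pr:count} is available for the sets $S_i$.

Consider the fiber-finite set
\[ Q:=\{(v_1,w,v,w_1)\in U^4: wv^{-1}=w_1v_1^{-1}\}. \]
Let $p=(v_1,w)$ and $p'=(v_1',w')$, and put $\rho=v_1(v_1')^{-1}$. If $(v,w_1)\in\Gamma_p\cap\Gamma_{p'}$, then $wv^{-1}v_1=w_1=w'v^{-1}v_1'$, and so
\[ v^{-1}\rho\,v=w^{-1}w'. \]
The solutions $v$ of this equation, if there are any, form a coset of the centralizer of $\rho$. Since $G$ is connected, $p$ and $p'$ can be related only if $\rho$ lies in the center $Z(G)$ and $w'=w\rho$. Therefore
\[ \dim\Sigma\le2d+\dim Z(G)<3d, \]
and $Q$ is not degenerate. The Cauchy--Schwarz inequality and Proposition~\ref{pr:count} now give
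\[ T^2\le|S_1|\,|Q\cap(S_2\times S_3\times S_2\times S_3)|\ll\tau^{2/3}n^{11/3+\eps}. \]
Thus $T\ll\tau^{1/3}n^{11/6+\eps}$, which completes the proof of Theorem~\ref{th:main}. \qed

\subsection{Surfaces in $\CC^3$}\label{sec:complex}

We now prove Theorem~\ref{th:complex}. The surface $V$ is admissible, with $W_i=\CC$, and we can take $\tau=O(1)$. We follow Section~\ref{sec:three}, but bound $I$ using Theorem~\ref{th:ssz}.

Let $Q$ and $Y$ be as in Section~\ref{sec:three}, and let $Q^*=\{(q,p):(p,q)\in Q\}$. Lemma~\ref{le:group}, with the first two coordinates of $V$ exchanged, shows that $Q^*$ is not degenerate either. Let $Y^*\subset\CC^2$ be the corresponding subvariety from Lemma~\ref{le:related}(iii).

Let $\gamma_p$ be the union of the one-dimensional components of the closure of $\Gamma_p$. The sets $\gamma_p$ and $\Gamma_p$ differ in $O(1)$ points. Hence the constructible set $\{(p,q):q\in\gamma_p\setminus\Gamma_p\}$ has dimension at most $2$. After enlarging the proper subvariety $Y^*$, we may assume that each $q\notin Y^*$ lies in $\gamma_p\setminus\Gamma_p$ for only $O(1)$ values of $p$.

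When defining $E$, also discard the $O(n)$ solutions for which $\{b\}\times\CC\subset Y^*$. Choose $M$ as in \eqref{eq:M}; again we are done if $M>n$. Only $O(|E|)$ of the pairs from Corollary~\ref{co:neighbors} have $(b,b')\in Y^*$. So the proof of \eqref{eq:lower} gives
\[ |E|\ll I^*:=|Q\cap((N_A\setminus Y)\times(N_B\setminus Y^*))|. \]

Each element of $N_A\setminus Y$ is related to $O(1)$ others. We can therefore color this set with $O(1)$ colors so that distinct related elements receive different colors. Do the same for $N_B\setminus Y^*$, using the relation defined by $Q^*$.

Fix one color class on each side. The curves $\gamma_p$ from the first class have bounded degree, and no two share a component. So any two of them meet in $O(1)$ points. For distinct $q,q'$ in the second class, only $O(1)$ values of $p$ satisfy $q,q'\in\Gamma_p$. By the choice of $Y^*$, only $O(1)$ values satisfy $q,q'\in\gamma_p$. Theorem~\ref{th:ssz} thus applies to each pair of classes. The points of $\Gamma_p\setminus\gamma_p$ add only $O(nM)$ to the count, and we obtain
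\[ |E|\ll I^*\ll(nM)^{4/3+\eps}\ll\left(\frac{n^{3+\eps}}{|E|}\right)^{4/3+\eps}. \]
Hence $|E|\ll n^{12/7+O(\eps)}$. Since $\eps$ is arbitrary, Theorem~\ref{th:complex} follows. \qed

\end{document}
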